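\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\bB}{\mathbf B}
\newcommand{\be}{\mathbf e}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Area-minimizing currents with rough asymptotic boundary]{Area-minimizing currents in hyperbolic space with rough asymptotic boundary}
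\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove regularity at infinity in hyperbolic space, in every dimension and codimension, when the asymptotic boundary is only Reifenberg flat. Such a boundary may be merely $C^1$, or fractal. With no hypothesis on the mass, a stationary integral varifold approaches an integer multiple of a smooth minimal submanifold, and it is smooth near infinity if that integer is one. An area-minimizing current of arbitrary multiplicity is a sum of disjoint smooth sheets near each point of an open dense subset of the boundary. This extends theorems of Jiang and Xie on minimizing currents of multiplicity one with $C^{1,\alpha}$ boundary, $\alpha>0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers $2\le n<m$ and realize hyperbolic space as
\[
\Hy^m=\{p=(x,t):x\in\R^{m-1},\ t>0\},\qquad g=t^{-2}(dx^2+dt^2).
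\]
A \emph{half-ball} is a set $D_r(\xi)=\{p\in\Hy^m:|p-(\xi,0)|<r\}$. Anderson \cite{An} showed that a closed oriented $(n-1)$-submanifold $\Gamma$ of $\{t=0\}$ is the asymptotic boundary of an area-minimizing locally rectifiable $n$-current $T$. For hypersurfaces, Hardt and Lin \cite{HL} proved that $T$ is smooth near $\Gamma$. In higher codimension, Lin \cite{Lin} proved this for chains modulo $2$ and raised the question for currents.

Jiang and Xie \cite[Theorem 1.2]{JX1} answered it when $\Gamma\in C^{1,\alpha}$ with $0<\alpha\le1$, $T$ is normal in the Euclidean metric, and $\partial T=[\Gamma]$. In that case $\supp T\cup\Gamma$ is a $C^{1,\alpha}$ manifold with boundary near $\Gamma$. Their local version assumes a projection of multiplicity one and a growth bound for the mass. In \cite{JX2} they removed the growth bound, using the doubling theorem of Colding and Minicozzi \cite{CM}. That result keeps three hypotheses: $\Gamma$ has H\"older continuous tangent planes, $T$ minimizes area, and the multiplicity is one.

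Throughout this paper the first hypothesis is replaced by the following one.

\begin{definition}
A closed set $\Gamma\subset\R^{m-1}$ is \emph{$\delta$-flat near} $\xi_0\in\Gamma$ if there is $r_0>0$ with the following property. For all $\xi\in\Gamma$ with $|\xi-\xi_0|<r_0$ and all $r<r_0$, there is an affine $(n-1)$-plane $L\ni\xi$ such that, in $\{|x-\xi|\le r\}$, each of $\Gamma$ and $L$ lies within $\delta r$ of the other.
\end{definition}

A $C^1$ submanifold is $\delta$-flat for every $\delta>0$. The class also contains Lipschitz graphs of small slope, and snowflakes of dimension greater than $n-1$.

\begin{assumption}\label{ass}
The set $\Gamma$ is $\delta$-flat near $\xi_0$, and $V$ is a stationary integral $n$-varifold in a half-ball centered at $\xi_0$. Near $\xi_0$, the Euclidean closure of $\supp V$ meets $\{t=0\}$ in $\Gamma$.
\end{assumption}

We assume nothing about the growth of the mass. Distances and masses are hyperbolic unless we say otherwise, and $\bB_r(p)$ denotes a geodesic ball of $\Hy^m$.

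\begin{theorem}[Multiplicity at infinity]\label{thm-A}
For $1\le\lambda<n$ there is $\delta=\delta(m,\lambda)>0$ such that Assumption \ref{ass} implies the following in some half-ball centered at $\xi_0$. There are a smooth minimal submanifold $M$, constructed from $\Gamma$ alone, with second fundamental form $|A_M|\le C\delta$, and an integer $Q\ge1$, such that:
\begin{enumerate}
\item $\dist(p,M)\le C' t(p)^\lambda$ for $p\in\supp V$.
\item $\|V\|(\bB_1(y))/\operatorname{vol}(M\cap\bB_1(y))\to Q$ uniformly as $y\in M$ and $t(y)\to0$.
\item If $V$ is the varifold of an area-minimizing current $T$, then the nearest point projection maps $T$ to $\pm Q[M]$. If also $\Gamma\in C^1$, then $T$ is normal in the Euclidean metric and $\partial T=\pm Q[\Gamma]$.
\end{enumerate}
\end{theorem}

We call $Q$ the \emph{multiplicity} at $\xi_0$. It is locally constant on $\Gamma$.

\begin{theorem}[Multiplicity one]\label{thm-B}
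There is $\delta=\delta(m)>0$ such that, if Assumption \ref{ass} holds and $Q=1$, then near $\xi_0$ the varifold $V$ is a smooth embedded minimal submanifold with $|A|\le C\delta$. If $\Gamma\in C^{1,\alpha}$ with $0\le\alpha\le1$, then $\supp V\cup\Gamma$ is a $C^{1,\alpha}$ manifold with boundary near $\xi_0$, orthogonal to $\{t=0\}$.
\end{theorem}

A point $\xi\in\Gamma$ is \emph{regular} for $T$ if, in some half-ball centered at $\xi$, we have $T=\sum_iQ_i[M_i]$, where the $M_i$ are finitely many disjoint smooth minimal submanifolds, each asymptotic to $\Gamma$ with multiplicity one. Theorem \ref{thm-B} then applies to each $M_i$. Our main result is the following.

\begin{theorem}[Arbitrary multiplicity]\label{thm-C}
For every $Q\ge1$ there is $\delta=\delta(m,Q)>0$ with the following property. Suppose that Assumption \ref{ass} holds and that $V$ is the varifold of an area-minimizing current $T$ of multiplicity $Q$ at $\xi_0$. Then the regular points form an open dense subset of a neighborhood of $\xi_0$ in $\Gamma$.
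\end{theorem}

For $C^1$ boundaries every smallness condition above holds automatically.

\begin{corollary}
Let $\Gamma$ be a closed $C^1$ submanifold and let $T$ be any area-minimizing locally rectifiable current asymptotic to $\Gamma$. Near $\Gamma$, the current $T$ is normal in the Euclidean metric, and $\partial T$ has a constant multiplicity $Q_j\geq1$ on each component $\Gamma_j$. The regular points are open and dense in $\Gamma$, and they include every $\Gamma_j$ with $Q_j=1$.
\end{corollary}

\begin{remark}
Flatness cannot be weakened to ``Lipschitz graph''. The Lawson--Osserman cone $\Gamma\subset\R^7$ is a Lipschitz graph calibrated by a constant $4$-form $\phi$ \cite{HvL}. Hence $\Gamma\times(0,\infty)\subset\Hy^8$ is calibrated by $t^{-5}\phi\wedge dt$. It has multiplicity one and is singular along a ray reaching infinity. Also, Theorem \ref{thm-A}(1) fails for $\lambda>n$. Indeed, the minimal hypersurfaces $\{x^n=u(t)\}\subset\Hy^{n+1}$ with $u(0)=0$ and $u'(1+u'^2)^{-1/2}=ct^n$ lie at mutual distance comparable to $t^n$.
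\end{remark}

Theorem \ref{thm-C} does not estimate the size of the exceptional set, and we do not prove it for varifolds that are only stationary. For Euclidean analogues with smooth boundary, see De Lellis, De Philippis, Hirsch and Massaccesi \cite{DDHM}, and Fleschler and Resende \cite{FR}.

The arguments of \cite{HL,Lin,JX1,JX2} compare $T$ with vertical planes, so their error terms reflect the roughness of $\Gamma$. We compare $T$ with curved minimal submanifolds instead, and obtain errors that decay however rough $\Gamma$ is. Several ingredients come from earlier work. Small curvature for minimal discs spanning nearly round quasicircles is due to Seppi \cite{Se}. The convexity of the distance to a strongly stable submanifold, and the associated calibration, appear in Tsai--Wang \cite{TW} and Lotay--Schulze \cite{LS}. The doubling argument adapts \cite{CM}. We rely on Almgren's approximation theory in the form given by De Lellis and Spadaro \cite{DS1,DS2}, but not on the center manifold. In its place we use exact minimal graphs, as Brena, De Lellis and Franceschini \cite{BDF} do for stationary varifolds. Our unique continuation theorem is related to those of Mazzeo \cite{Ma} for linear equations at infinity and of Brena and Decio \cite{BD} at interior points. Carleman estimates for multivalued maps were derived from variations by Halavati and Spolaor \cite{HS}.

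Section \ref{sec-pre} constructs $M$. Section \ref{sec-mass} proves Theorems \ref{thm-A} and \ref{thm-B}. Section \ref{sec-app} approximates $T$ by multivalued graphs over a minimal submanifold. Section \ref{sec-uc} proves unique continuation at infinity, and Section \ref{sec-reg} proves Theorem \ref{thm-C}.

\section{Preliminary}\label{sec-pre}

Constants $C,c$ depend only on $m$ and $\lambda$, and from Section \ref{sec-app} on also on $Q$. Primed constants may depend on $\Gamma$ and $V$. We take $\xi_0=0$ and write $D_r=D_r(0)$. After a dilation, Assumption \ref{ass} holds on as large a half-ball, and up to as large a scale, as we wish. To \emph{normalize at} $(x,t)$ is to apply the isometry $q\mapsto(q-(x,0))/t$. Intrinsic balls in a submanifold are written $B_r(y)$.

For an $n$-plane $S$ put $\Delta_S\psi=\operatorname{tr}_S\nabla^2\psi$. If $\{\psi\ge0\}\cap\supp V$ is compact, stationarity gives
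\begin{equation}\label{test}
0=\frac13\int\Delta_S\psi_+^3\,dV=\int\big(\psi_+^2\Delta_S\psi+2\psi_+|\nabla_S\psi|^2\big)\,dV .
\end{equation}
To $D_r(\xi)$ we associate $\ell=(r^2-|x-\xi|^2-t^2)/(2rt)$, the hyperbolic sine of the signed distance to its boundary. It satisfies $\nabla^2\ell=\ell g$ and $|\nabla\ell|^2=1+\ell^2$. Also $\nabla^2t^{-1}=t^{-1}g$.

\begin{lemma}\label{lem-hull}
On $\supp V\cap D_{100}$ we have $\dist_{\R^{m-1}}(x,\Gamma)\le7\sqrt\delta\,t$. If $\Gamma\in C^{1,\alpha}$ with $\alpha>0$, then $\dist_{\R^{m-1}}(x,\Gamma)\le C't^{1+\alpha}$ near $0$.
\end{lemma}

\begin{proof}
By \eqref{test} with $\psi=\ell$, the support avoids every half-ball whose closed flat face misses $\Gamma$. So a nearest point $\xi\in\Gamma$ satisfies $|x-\xi|\le t$. Let $r=t/\sqrt\delta$, and let $L$ be the plane for $\xi$ at scale $3r$. Write $x=x'+h\nu$ with $x'\in L$, $\nu\perp L$, $|\nu|=1$ and $0\le h\le t$. The open ball of radius $r(1-3\delta)$ about $x'+r\nu$ misses $\Gamma$. Hence $(r-h)^2+t^2\ge r^2-6t^2$, so $h\le4\sqrt\delta\,t$. Finally $x'$ is within $3\sqrt\delta\,t$ of $\Gamma$.

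In the second case write $x=\xi+h\nu$ with $\nu\perp T_\xi\Gamma$. Then $\langle\xi'-\xi,\nu\rangle\le C'|\xi'-\xi|^{1+\alpha}$ for $\xi'\in\Gamma$. With $r=t^{1-\alpha}/(2C')$ this gives $|\xi'-\xi-r\nu|^2\ge r^2-t^2$. Hence $(r-h)^2+t^2\ge r^2-t^2$, and $2rh\le3t^2$.
\end{proof}

\begin{lemma}\label{lem-base}
There is a smooth $n$-submanifold $\Sigma$, lying within $C\delta$ of $Z=\Gamma\times(0,\infty)$, with the following property. After normalizing at any $p\in Z\cap D_{1000}$, in $\bB_{10}(p)$ it is a graph over a vertical half-plane through $p$, with $C^j$ norm at most $C_j\delta$ for each $j$.
\end{lemma}

\begin{proof}
We average approximating planes, as in \cite{FMN}. Fix a large absolute constant $R$ and a maximal $1$-separated set $p_i=(\xi_i,t_i)$ in $Z\cap D_R$. Let $\chi_i$ be a partition of unity near $Z$, supported in $\bB_3(p_i)$ and with bounded derivatives. Let $P_i$ be the projection of $\R^{m-1}$ normal to the plane for $\xi_i$ at scale $Rt_i$. Let $P$ be the spectral projection of $\sum\chi_iP_i$ for the eigenvalues near $1$. Define $\Sigma$ as the zero set of $P\sum\chi_iP_i(x-\xi_i)$ in the $\frac12$-neighborhood of $Z$.

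After normalizing at $p$, all the planes that matter in $\bB_{20}(p)$ agree up to $O(\delta)$ with one plane, with normal projection $P_0$. So $P=P_0+O(\delta)$ and $\sum\chi_iP_i(x-\xi_i)=P_0x+O(\delta)$ in every $C^j$. The implicit function theorem applies.
\end{proof}

Along the gradient lines of $t$ on $\Sigma$ we have $|dx/dt|\le C\delta$. Following them up to the level $t=r$ carries $\Sigma\cap D_r(\xi)$, for $\xi\in\Gamma$, into a single graph. This proves:

\smallskip
\noindent(F) \emph{$\Sigma\cap D_r(\xi)$ is contractible in $\Sigma\cap D_{2r}(\xi)$. Any two of its points are joined there by a path along which the integral of $t^\lambda$ is at most $Cr^\lambda$.}
\smallskip

For a normal section $v$ on $\Sigma\cap D_{100}$, let $\|v\|_j$ be its $C^{j,1/2}$ norm, computed uniformly on unit balls. Its graph is $\{\exp_yv(y)\}$. Let $\cH(v)$ be minus the Euler--Lagrange operator of the area of the graph. We fix a small $\eps_0=\eps_0(m)>0$, and take $\delta$ much smaller.

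\begin{lemma}\label{lem-solve}
If $\|v\|_5\le\eps_0$ and $\|f\|_3\le\eps_0$, there is $w$ with $\|w\|_5\le C\|f\|_3$ and $\cH(v+w)=\cH(v)+f$ on $\Sigma\cap D_{50}$.
\end{lemma}

\begin{proof}
Put $\mathcal L=\Delta^\perp-n$, which is $D\cH(0)$ when $\Sigma$ is totally geodesic. By Lemma \ref{lem-base}, $\|D\cH(v)-\mathcal L\|\le C(\delta+\|v\|_5)$. Let $G$ be the Dirichlet Green operator of $\mathcal L$ on $\Sigma\cap D_{500}$, obtained by exhaustion. The maximum principle for $|Gf|$ gives $\sup|Gf|\le n^{-1}\sup|f|$. Interior Schauder estimates then give $\|Gf\|_5\le C\|f\|_3$ for $f$ supported in $D_{60}$. Take a Euclidean cutoff $\chi$ between $D_{50}$ and $D_{60}$; its hyperbolic derivatives are bounded. The map
\[
w\mapsto G\big[\chi\,(f+\mathcal Lw-\cH(v+w)+\cH(v))\big]
\]
is a contraction on the ball of radius $C\|f\|_3$.
\end{proof}

A \emph{sheet} is the graph $N$ of a section with $\|v\|_5\le\eps_0$. It is a \emph{sheet in} an open set $U\subset D_{10}$ if it is minimal in $U$. Since $\|\cH(0)\|_3\le C\delta$, Lemma \ref{lem-solve} gives a sheet $M$ in $D_{10}$, the graph of a section $v_0$ with $\|v_0\|_5\le C\delta$. Property (F) transfers to $M$. By Lemma \ref{lem-hull}, $\supp V\cap D_{10}$ lies within $C\sqrt\delta$ of $M$.

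Given a sheet $N$, let $d$ be the distance to it and $\pi$ the nearest point projection. We always work where $d\le3\eps_0$. Let $\vec N$ be the unit $n$-vector orthogonal to the fibers of $\pi$, and put $\omega=\pi^*\operatorname{vol}_N$. For an $n$-plane $S$, let $\vartheta$ be the Hilbert--Schmidt norm of the projection of $S$ to the fiber.

\begin{lemma}\label{lem-tube}
Over the part of $N$ that is minimal, for every $n$-plane $S$ and every orientation $\vec S$ of it,
\begin{gather}
\Delta_Sd\ge(n-C|A|^2-Cd^2)\,d-\tfrac12|\nabla_Sd|^2,\qquad \Delta_Sd^2\ge\vartheta^2,\label{convex}\\
c\,(d^2+|\vec S-\vec N|^2)\le1-\omega(\vec S)\le C(d^2+|\vec S-\vec N|^2).\label{calib}
\end{gather}
If $Y$ is a vector field on $N$ and $\tilde Y$ is dual to the pullback by $\pi$ of its dual form, then
\begin{equation}\label{horiz}
|\dv_S\tilde Y-(\dv_NY)\circ\pi|\le C\|Y\|_{C^1}(d+\vartheta).
\end{equation}
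\end{lemma}

\begin{proof}
At $\exp_y(d\nu)$, let $\kappa_i$ be the principal curvatures of $N$ in the direction $\nu$, so that $\sum\kappa_i=0$. The Hessian of $d$ has the eigenvalue $0$ on $\nabla d$ and $\coth d$ on the rest of the fiber. Its remaining eigenvalues are
\[
\mu_i=\frac{\tanh d-\kappa_i}{1-\kappa_i\tanh d},\qquad\text{with}\quad|\mu_i|\le\tfrac12,\quad \sum\mu_i\ge(n-2|A|^2)\tanh d.
\]
Therefore $\Delta_Sd\ge\sum\mu_i-\frac12\vartheta^2+\coth d\,(\vartheta^2-|\nabla_Sd|^2)$. This gives \eqref{convex}, because $|\nabla_Sd|\le\vartheta$ and $d\coth d\ge1$.

Next, $\omega(\vec S)=J^{-1}\langle\vec S,\vec N\rangle$, where
\[
J=\prod(\cosh d-\kappa_i\sinh d)=1+\tfrac12\Big(n-\sum\kappa_i^2\Big)d^2+O(d^3).
\]
This gives \eqref{calib}. The left side of \eqref{horiz} vanishes when $d=\vartheta=0$, and the estimate follows.
\end{proof}

By \eqref{convex}, $d^2$ is subharmonic on a stationary integral varifold. The mean value inequality \cite[\S17]{Si} and the test field $\chi^2\nabla d^2$ give
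\begin{equation}\label{mvi}
d(p)^2\le Cr^{-n}\int_{\bB_r(p)}d^2\,d\|V\|,\qquad \int\chi^2\vartheta^2\,dV\le C\int|\nabla\chi|^2d^2\,d\|V\|,
\end{equation}
for $p\in\supp V$, $r\le1$ and cutoff functions $\chi$.

\section{From Flatness to Mass Bounds and Regularity}\label{sec-mass}

\begin{lemma}[Decay]\label{lem-decay}
Let $1\le\lambda<n$. Let $N$ be a sheet in $D_r(\xi)$, and let $V$ be a stationary integral varifold in $D_r(\xi)$ with $d\le\beta$ on its support. If $\beta+\sup|A_N|\le c(m,\lambda)$, then $d\le C\beta(t/r)^\lambda$ on $\supp V\cap D_{0.9r}(\xi)$.
\end{lemma}

\begin{proof}
We have $\Delta_St^{-1/2}\le\frac n2t^{-1/2}$ and
\[
\Delta_S\ell^{-\lambda}\le\lambda\big((\lambda+1)(1+\ell^{-2})-n\big)\ell^{-\lambda}.
\]
Since $\lambda(\lambda+1-n)<n$, there are $c_0>0$ and $\ell_0\ge1$ such that, for every $\eta>0$, the function $f=\beta(\ell_0/\ell)^\lambda+\eta t^{-1/2}$ satisfies $\Delta_Sf\le(n-c_0)f$ and $|\nabla f|\le Cf$ on $\{\ell\geq\ell_0\}$. Put $\psi=d-f$. The set $\{\psi\ge0\}\cap\supp V$ is compact in $\{\ell>\ell_0\}$. Where $\psi>0$, \eqref{convex} gives
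\[
\Delta_S\psi\ge\tfrac12c_0d-|\nabla_S\psi|^2-Cf^2\ge\tfrac14c_0d-|\nabla_S\psi|^2 .
\]
As $\psi<2$, \eqref{test} forces $\psi\le0$ on $\supp V$. Let $\eta\to0$, and note that $\ell\ge cr/t$ on $D_{0.9r}(\xi)$.
\end{proof}

We choose $\eps_0$ so that the lemma, with $\lambda=1$, applies to any pair of sheets.

\begin{proof}[Proof of Theorem \ref{thm-A}]
Lemma \ref{lem-decay} with $N=M$ gives (1). Put $\mu=\pi_\#\|V\|$, and let $y\in M$ be close to $0$.

\emph{Step 1: doubling.} On $B_4(y)$ choose $h$ with $\|h\|_{C^2}\le C$ such that $h\ge1$ on $B_3(y)$, $h\le-1$ on $\partial B_4(y)$, and $\Delta_Mh\ge2$ outside $B_1(y)$. A large multiple of $e^{-k\dist(y,\cdot)^2}-e^{-12k}$ will do, for $k$ large. Let $\psi=h\circ\pi+C_1d^2$. By \eqref{convex} and \eqref{horiz},
\[
\Delta_S\psi\ge\Delta_Mh-C(d+\vartheta)+C_1\vartheta^2\ge\Delta_Mh-1
\]
if $C_1$ is large and $d$ is small. Then \eqref{test} gives $\mu(B_3(y))\le C\mu(B_1(y))$.

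\emph{Step 2: convergence of the mass.} Let $\phi_y$ be a fixed bump function of the distance to $y$, constant on $B_1(y)$, supported in $B_{3/2}(y)$, and normalized by $\int_M\phi_y=1$. Put $a(y)=\int\phi_y\,d\mu$. A unit derivative of $\phi_y$ in $y$ has mean zero. So it equals $\dv_MY$ for some $Y$ supported in $B_2(y)$ with $\|Y\|_{C^1}\le C$. Stationarity, \eqref{horiz}, \eqref{mvi}, (1) and Step 1 give
\[
|\nabla a(y)|\le C\int_{\pi^{-1}(B_2(y))}(d+\vartheta)\,dV\le Ct^\lambda\mu(B_3(y))\le Ct^\lambda a(y).
\]
Since $0$ is in the closure of $\supp V$, (F) shows that $a>0$ near $0$. It also shows that $\log a$ oscillates by at most $Cr^\lambda$ on $M\cap D_r(\xi)$. Thus $a$ extends continuously to $\Gamma$, with positive finite values.

Let $y_\nu\to\xi\in\Gamma$, and normalize at $y_\nu$. Along a subsequence, $M$ converges smoothly in $\bB_5(y_\nu)$ to a connected minimal submanifold $M_\infty$. The masses are bounded. By (1) and Allard's compactness and constancy theorems \cite{Al,Si}, $V$ converges to an integer multiple of $M_\infty$. So $a(\xi)$ is a positive integer, equal to a constant $Q$ near $0$. This proves (2).

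\emph{Step 3: currents.} By (F) and the constancy theorem, $\pi_\#T=Q'[M]$ near $0$ for some integer $Q'$. The normalized currents converge to $Q'[M_\infty]$. Their mass measures converge as well, because they minimize area \cite[Theorem 34.5]{Si}. Hence $|Q'|=Q$.

Now let $\Gamma\in C^1$. The part of $\supp T$ near $0$ with $r/2<t<r$ is covered by $C'r^{1-n}$ unit balls, each carrying Euclidean mass at most $C'r^n$. So the Euclidean mass in $\{t<r\}$ is at most $C'r$, and some slices $\{t=r_j\}$ with $r_j\to0$ have bounded mass. Therefore $T$ is locally integral, and $\partial T=Q''[\Gamma]$ near $0$ by the constancy theorem. The Euclidean projection of $T$ to the vertical half-plane over $T_0\Gamma$ then has multiplicity $\pm Q''$. By Lemma \ref{lem-hull} with $\delta\to0$, the currents normalized at $(0,t)$ converge to $\pm Q$ times this half-plane as $t\to0$. Thus $|Q''|=Q$.
\end{proof}

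\begin{proof}[Proof of Theorem \ref{thm-B}]
If $Q=1$, the convergence in Step 2 is smooth by Allard's regularity theorem \cite{Al}. So near $0$ the varifold is a normal graph over $M$, and the graph function tends to zero with all its derivatives as $t\to0$. This proves the first assertion.

Let $\Gamma$ be the graph of $\varphi\in C^{1,\alpha}$ over $T_0\Gamma$. Put $\varpi(t)=C't^\alpha$ if $\alpha>0$. If $\alpha=0$, let $\varpi$ be a suitable function tending to zero with $t$. Normalize at $(\xi,t)$, with $\xi\in\Gamma$. By Lemma \ref{lem-hull}, the support in the ball of radius $2$ is a minimal graph with bounded derivatives, lying within $\varpi(t)$ of the vertical half-plane over $T_\xi\Gamma$. By Schauder estimates, its first and second derivatives over that half-plane are $O(\varpi)$ on a smaller ball. Hence $\supp V$ is, near $0$, the Euclidean graph of a function $u(x',t)$ with
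\[
|u-\varphi|\le Ct\varpi(t),\qquad|Du-(D\varphi,0)|\le C\varpi(t),\qquad|D^2u|\le C\varpi(t)/t .
\]
These bounds show that $u$ is $C^{1,\alpha}$ up to $t=0$, where $u_t=0$.
\end{proof}

\section{Approximation over a Minimal Sheet}\label{sec-app}

From now on $T$ minimizes area and $\pi_\#T=Q[M]$. We work in a half-ball about $0$ so small that $\|T\|(\bB_r(p))\le Cr^n$ for $r\le1$. This is possible by Theorem \ref{thm-A}(2) and monotonicity.

We use the theory of multivalued Sobolev maps from \cite{DS1}. Products such as $\langle u,\nabla u\rangle$ are summed over the values, $\bar u$ is the average, and $\mathcal G$ is the distance between $Q$-tuples. We use Lipschitz extension, the Poincar\'e inequality, compactness, and the following facts.

\begin{itemize}
\item[(A)] \cite[Proposition 3.2]{DS2} Let $S$ be an integral current without boundary in a Euclidean cylinder over $B_{4s}$, projecting to $Q'[B_{4s}]$, with cylindrical excess $E'$. Let $16^nE'<\Lambda<1$. Over the part of $B_{3s}$ where the maximal function of the excess measure is less than $\Lambda$, the current $S$ agrees with the graph of a $Q'$-valued function with Lipschitz constant $C\Lambda^{1/2}$.
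\item[(B)] \cite[Theorem 2.4]{DS2} Suppose also that $S$ minimizes area in a submanifold with second fundamental form bounded by $\mathbf A$, and that $E'$ and $s\mathbf A$ are small. Then there is $f$ on $B_s$ with $\operatorname{Lip}f\le C(E'^{\gamma_1}+s\mathbf A)$, whose graph agrees with $S$ outside a set of measure $CE'^{\gamma_1}(E'+s^2\mathbf A^2)s^n$. The mass of $S$ over $B_s$ differs from $Q'|B_s|+\frac12\int|Df|^2$ by at most the same amount. Here $\gamma_1>0$.
\item[(C)] \cite[Proposition 3.10]{DS1} The energy of a Dir-minimizer on $B_r\subset\R^n$ is at most $r/\kappa_0$ times the energy of its trace, where $\kappa_0>n-2$ is a constant.
\item[(D)] \cite[Theorem 2.1]{DS1} The space of $Q$-tuples embeds in a bi-Lipschitz way as a Lipschitz retract of a Euclidean space. So two maps $w_1,w_2$ can be joined across a layer, using a cutoff $\zeta$, with energy there at most $C\int(|\nabla w_1|^2+|\nabla w_2|^2+\mathcal G(w_1,w_2)^2|\nabla\zeta|^2)$.
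\end{itemize}

Let $N$ be a sheet which is minimal on a connected open set $\Omega\subset N$. A \emph{piece} of $T$ over $\Omega$ is its restriction to a relatively open and closed subset of $\supp T\cap\pi^{-1}(\Omega)$. A piece minimizes area and projects to $Q'[\Omega]$, where $Q'$ is its \emph{degree}. In this section $T$ denotes a piece with $1\le Q'\le Q$, and all balls lie in $\Omega$. Put
\[
q=1-\omega(\vec T),\qquad\be(B)=\int_{\pi^{-1}(B)}q\,d\|T\|=\|T\|(\pi^{-1}(B))-Q'|B| .
\]

\begin{lemma}\label{lem-cacc}
If $d\le b\le\rho\le1$ on $\supp T$ over $B_{2\rho}$, then $\be(B_\rho)\le Cb^2\rho^{n-2}$.
\end{lemma}

\begin{proof}
Let $\rho\le r<r'\le2\rho$. Let $\zeta$ be a cutoff equal to $0$ on $B_r$ and to $1$ near and outside $\partial B_{r'}$, and set $F(\exp_yz)=\exp_y(\zeta(y)z)$. Then $F^*\omega=\omega$, and
\[
|F_*\vec T|-\omega(\vec T)\le Cq+Cd^2|\nabla\zeta|^2 .
\]
This follows from \eqref{calib} when $q$ and $d|\nabla\zeta|$ are small, and otherwise from $|F_*\vec T|\le C(1+d|\nabla\zeta|)$. Over $B_r$ we have $F_\#T=Q'[B_r]$. Minimality therefore gives
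\[
\be(B_r)\le C\,\be(B_{r'}\setminus B_r)+Cb^2\rho^n(r'-r)^{-2}.
\]
Fill the hole and iterate.
\end{proof}

Apply this to the whole current and to $M$. In each unit ball, the set where $|\vec T-\vec M|>\frac1{10}$ has mass $O(t^2)$. On the other hand, a piece has mass at least $cr^n$ in $\bB_r(p)$ for each $p$ in its support. So a piece passing through a ball of definite size close to infinity has positive degree. The degree is at most $Q$, since degrees add. All the pieces used later are of this kind.

Write the Jacobi operator of $N$ as $\Delta^\perp-\cB$, so that $\frac n2\le\cB\le n$. For a multivalued normal section put $\cJ(w)=\int|\nabla w|^2+\langle\cB w,w\rangle$. If $|w|+|\nabla w|\le\Lambda$ is small, the area of the graph exceeds $Q'$ times the area of the base by $(\frac12+O(\Lambda))\cJ(w)$. Below, $\gamma=\gamma(m,Q)>0$ is decreased finitely many times.

\begin{lemma}\label{lem-app}
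Suppose that $\rho\le\frac1{10}$ and $\be(B_{8\rho})\le E\rho^n$, with $E>0$ small. Then there are a Lipschitz $Q'$-valued normal section $u$ on $B_\rho$ and a set $\cK\subset B_\rho$ such that:
\begin{enumerate}
\item $T$ is the graph of $u$ over $\cK$, and $\|T\|(\pi^{-1}(B_\rho\setminus\cK))\le CE^{1+\gamma}\rho^n$. The values of $u$ are bounded by $\sup_{\supp T}d$, and $|u|+|\nabla u|\le CE^\gamma$.
\item $|\be(B)-\frac12\cJ(u;B)|\le CE^{1+\gamma}\rho^n$ for all Borel sets $B\subset B_\rho$.
\item If $w=u$ outside $B_{3\rho/4}$ and $|w|+|\nabla w|\le\Lambda$ is small, then
\[
\cJ(u)\le(1+C\Lambda)\cJ(w)+CE^{1+\gamma}\rho^n .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{calib} and \eqref{mvi}, $d^2\le CE$ on $\supp T$ over $B_{7\rho}$. Rescale the metric so that $\rho=1$. We first show that, for some $\gamma_2>0$,
\begin{equation}\label{L4}
\int_{\pi^{-1}(B_6)}q^2\,d\|T\|\le CE^{1+\gamma_2}.
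\end{equation}
For $p\in\supp T$ over $B_6$, let $r=r(p)$ be the largest $r\le\frac12$ with $\int_{\bB_r(p)}q\,d\|T\|\ge r^{n+2}$. Then $r\le E^{1/(n+2)}$, and $r>0$ at almost every point where $q>0$. Embed a neighborhood of $p$ isometrically in a Euclidean space, with bounded second fundamental form. Since $\vec N$ is Lipschitz, the maximality of $r$ gives
\[
\int_{\bB_{100r}(p)}|\vec T-\vec N(p)|^2\,d\|T\|\le Cr^{n+2}.
\]
The mass ratios are bounded. By compactness, $\supp T$ is therefore, at scale $r$, as close as we wish to a bounded number of planes parallel to $\vec N(p)$. Hence the cylinder of radius $24r$ about $p$ can be truncated, at a height between $20r$ and $40r$, without meeting $\supp T$. In the truncated cylinder, (B) applies with $E'\le Cr^2$. It shows that $|\vec T-\vec N(p)|\le Cr^{\gamma}$ in $\bB_{5r}(p)$, outside a set of mass $Cr^{n+2+\gamma}$. Thus
\[
\int_{\bB_{5r}(p)}q^2\,d\|T\|\le C(E+r^\gamma)r^{n+2}.
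\]
A Vitali covering by disjoint balls $\bB_{r_i}(p_i)$ satisfies $\sum r_i^{n+2}\le E$. This proves \eqref{L4}.

Now use normal coordinates on $N$ and an orthonormal normal frame. By \eqref{calib}, the Euclidean excess measure in these coordinates is at most $C\be$. Apply (A) with $\Lambda=E^{\gamma_2/4}$. For a small $c$, the inequality $q\le c\Lambda+q^2/(c\Lambda)$ and \eqref{L4} give $\be\le2cQ\Lambda\operatorname{vol}+\be_1$ on $B_6$, where $\be_1$ has total mass at most $C\Lambda^{-1}E^{1+\gamma_2}$. By the maximal inequality, the exceptional set has measure at most $C\Lambda^{-2}E^{1+\gamma_2}$. The mass of $T$ over it obeys the same bound. Truncating the values of $u$ gives (1), and the area expansion gives (2).

For (3), choose a radius in $(\frac34,1)$ at which the slice of $T-\operatorname{graph}u$ has mass at most $CE^{1+\gamma}$. Fill this cycle by the isoperimetric inequality. Comparing $T$ with the graph of $w$ plus the filling, and using (2), gives (3).
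\end{proof}

\begin{lemma}\label{lem-var}
Suppose that $d\le b$ on $\supp T$ over $B_{16\rho}$, where $b$ is small and $|\log b|^{-2}\le\rho\le\frac1{20}$. Then Lemma \ref{lem-app} holds with its error terms replaced by $b^{2+\gamma}$. For functions $\zeta$ and vector fields $Y$ supported in $B_{\rho/2}$,
\begin{gather}
\Big|\int\zeta\big(|\nabla u|^2+\langle\cB u,u\rangle\big)+\langle u,\nabla_{\nabla\zeta}u\rangle\Big|\le b^{2+\gamma}\|\zeta\|_{C^1},\label{outer}\\
\Big|\int2\sum_i\langle\nabla_{\nabla_iY}u,\nabla_iu\rangle-|\nabla u|^2\dv Y\Big|\le C\int|Y||u||\nabla u|+b^{2+\gamma}\|Y\|_{C^2}.\label{inner}
\end{gather}
Moreover there is a Jacobi field $h$ on $B_{\rho/2}$ with $|h|\le b$ and $\|\bar u-h\|_{L^2}\le b^{1+\gamma}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-cacc} we may take $E=Cb^2\rho^{-2}$. Powers of $\rho$ are absorbed by decreasing $\gamma$. Let the test fields have norm one, and let $\eps=\pm E^{\gamma/2}$. In Lemma \ref{lem-app}(3) use two competitors. The first is $(1+\eps\zeta)u$. The second is the composition of $u$ with the time $\eps$ flow of $Y$, parallel transported back along the flow lines. The terms of second order are $O(\eps^2E\rho^n)$, so the first variations are $O(E^{1+\gamma/2}\rho^n)$. These are \eqref{outer} and \eqref{inner}. The integral on the right of \eqref{inner} accounts for $\cB$ and the curvature of the normal bundle.

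Let $h$ be the Jacobi field with the boundary values of $\bar u$ on $\partial B_{\rho/2}$. Then $|h|\le b$ by the maximum principle. Solve $(\cB-\Delta^\perp)\psi=(\bar u-h)/|\bar u-h|$ with zero boundary values, the right side being $0$ where $\bar u=h$. Extended by zero, $\psi$ has bounded Lipschitz norm. The competitor $u-E^{(1+\gamma)/2}\psi$ gives $\|\bar u-h\|_{L^1}\le CE^{(1+\gamma)/2}\rho^n$. Interpolate with $|\bar u-h|\le2b$.
\end{proof}

We identify $\Hy^n$ with a vertical half-plane. A \emph{minimizer} on a domain of $\Hy^n$ is a multivalued map to $\R^{m-n}$ that minimizes $\int|\nabla w|^2+n|w|^2$ on every compact subset.

\begin{lemma}[Blow-up]\label{lem-blow}
Consider a sequence of pieces $T_\nu$ over $\Omega_\nu\subset N_\nu$, for possibly different $\Gamma$ and $T$. Suppose that, after isometries, $N_\nu\to\Hy^n$ locally in $C^4$ and the $\Omega_\nu$ exhaust a domain $\Omega\subset\Hy^n$. Suppose that $b_\nu\to0$ and that $d/b_\nu$ is locally bounded on $\supp T_\nu$. Then, along a subsequence, the sets
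\[
\{(y,z/b_\nu):\exp_yz\in\supp T_\nu\}
\]
converge locally in Hausdorff distance to the graph of a continuous minimizer $w$ on $\Omega$.
\end{lemma}

\begin{proof}
\emph{Step 1.} In Lemma \ref{lem-app}, let $w\in W^{1,2}$ agree with $u$ outside $B_{\rho/2}$ and satisfy $|w|\le CE^\gamma$. We claim that
\begin{equation}\label{sob}
\cJ(u)\le\cJ(w)+CE\rho^n/|\log E| .
\end{equation}
We may assume $\cJ(w)\le\cJ(u)$. Let $\mathsf M$ be the maximal function of $|Dw|$. Since $\int\mathsf M^2\le CE\rho^n$, some $\Lambda\in[E^{\gamma/2},E^{\gamma/4}]$ satisfies $\Lambda^2|\{\mathsf M>\Lambda\}|\le CE\rho^n/|\log E|$. The map $w$ is $C\Lambda$-Lipschitz on $\{\mathsf M\le\Lambda\}$, and this set contains $B_\rho\setminus B_{3\rho/4}$. Extend this restriction and apply Lemma \ref{lem-app}(3). This proves \eqref{sob}.

\emph{Step 2.} Fix a smooth domain $\Omega'\Subset\Omega$ and write $b=b_\nu$. Lemma \ref{lem-app} applies, with $E=Cb^2$, on a finite cover of $\overline{\Omega'}$. The local approximations agree where all of them are exact. Extending this common restriction gives one map $u_\nu$ on $\Omega'$. Lemma \ref{lem-app} and \eqref{sob} hold for it with the same proofs, for competitors that differ from it on a fixed compact subset.

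A subsequence of $u_\nu/b$ converges in $L^2$, and weakly in $W^{1,2}$, to a map $w$. Let $w'$ be a bounded competitor for $w$. By (D), we can join $w'$ to $u_\nu/b$ across one of $J$ disjoint layers near $\partial\Omega'$ at a cost of at most $C/J+o(1)$. By \eqref{sob} and lower semicontinuity, the energy of $w$ exceeds that of $w'$ by at most $C/J$. Letting $J\to\infty$ and exhausting $\Omega$, we obtain a minimizer.

\emph{Step 3.} Fix a center $y$. Apply Lemma \ref{lem-app} on $B_\rho(y)$ with $E=\rho^{-n}\be(B_{8\rho})+b^2$, and let $\mathcal D(r)$ be the Dirichlet energy of $u$ on $B_r$ in normal coordinates. Compare $u$ with the Dir-minimizer that has the same trace on $\partial B_r$. By (C) and \eqref{sob},
\[
\mathcal D(r)\le\frac r{\kappa_0}\mathcal D'(r)+o(1)E\rho^n+Cb^2\rho^n\qquad\text{for a.e. }r<\rho/2,
\]
where $o(1)\to0$ as $E,\rho\to0$. Integrating, and using Lemma \ref{lem-app}(2), we get
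\[
\be(B_{\theta\rho})\le(C\theta^{\kappa_0}+o(1))\,\be(B_{8\rho})+Cb^2\rho^n\qquad(\theta<\tfrac12).
\]
Fix $\alpha\in(0,\frac12)$ with $n-2+2\alpha<\kappa_0$, and iterate with a small fixed $\theta$. We obtain $\be(B_r)\le Cb^2r^{n-2+2\alpha}$ as long as $b^2r^{2\alpha-2}$ is small. This holds down to $r_*=b^{1/(1-\alpha/2)}=o(b)$. In particular $w$ is H\"older continuous.

Let $u_r$ be the approximation on $B_r(y)$. By the Poincar\'e inequality, it is within $Cbr^\alpha$ in mean square of a constant $Q'$-tuple $a_r$. Since $u_r=u_{r/2}$ on most of $B_{r/2}$, summing over dyadic scales gives $\mathcal G(a_r,a_{r_*})\le Cbr^\alpha$ for $r\ge r_*$. Let $p=\exp_yz\in\supp T_\nu$. The ball $\bB_{r_*/2}(p)$ has mass at least $cr_*^n$, and most of it lies on the graph of $u_{r_*}$. So $z$ is within $Cr_*+Cbr_*^\alpha$ of a point of $a_{r_*}$. Hence $z/b$ is within $Cr^\alpha+o(1)$ of a value of $w(y)$, for every fixed small $r$. Conversely, each point of the graph of $w$ is a limit of points of the rescaled supports, by the $L^2$ convergence.
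\end{proof}

\begin{lemma}\label{lem-lin}
Let $w$ be a bounded continuous minimizer on $\Hy^n\cap D_1$, and put $W=t^{-n}w$.
\begin{enumerate}
\item $\|W\|_{C^{0,\alpha}}\le C\sup|w|$ on $D_{0.99}$ in the Euclidean metric, for some $\alpha=\alpha(m,Q)>0$. If $w$ is single-valued, the same bound holds in $C^1$.
\item The average $\bar w$ is a Jacobi field. If all values of $W(x,0)$ coincide for each $|x|<\rho$, then $w=Q'[\bar w]$ in $D_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outer variations give $\Delta|w|\ge n|w|$ weakly, and translations of the values give $\Delta\bar w=n\bar w$. Both $(1+\ell^2)^{-n/2}$ and $t^{-1/2}$ are supersolutions of $\Delta-n$. Hence $|w|\le(1+\ell^2)^{-n/2}\sup|w|$, and $W$ is bounded on smaller half-balls.

Since $\Delta t^n=nt^n$, the energy of $w$ equals $\int t^{n+2}|DW|^2\,dx\,dt$ up to a divergence. Following the classical device for such weights, put $\tilde W(x,y)=W(x,|y|)$ for $y\in\R^{n+3}$. Restricting competitors to the half-planes $\{(x,t\nu):t>0\}$ shows that $\tilde W$ is Dir-minimizing away from $\{y=0\}$. That set has zero capacity. So $\tilde W\in W^{1,2}_{\rm loc}$ by the Caccioppoli inequality. By (D), a bounded competitor can be changed to $\tilde W$ near $\{y=0\}$ at arbitrarily small cost. Thus $\tilde W$ is Dir-minimizing on smaller balls of $\R^{2n+2}$, and (1) follows from \cite[Theorem 3.9]{DS1}.

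For (2), subtract the average. The result is a Dir-minimizer vanishing on $\{y=0\}$ in the ball of radius $\rho$. Suppose it is not zero there. Then it has a nonzero tangent map at the origin, homogeneous of positive degree \cite[Theorem 3.19]{DS1}. Taking tangent maps $n-1$ more times at points of $\{y=0\}$, as in \cite[Lemma 3.24]{DS1}, gives a nonzero homogeneous Dir-minimizer on $\R^{n+3}$ depending only on $|y|$. Its trace on each sphere is constant, so the map is constant. This is impossible.
\end{proof}

\section{Unique Continuation at Infinity}\label{sec-uc}

\begin{theorem}\label{thm-uc}
There is $K=K(m,Q)$ with the following property. Let $T'$ be a piece of $T$ of positive degree in a half-ball centered at $\xi\in\Gamma$. Suppose that, for each $p\in\supp T'$, the set $\supp T'\cap\bB_{1/2}(p)$ lies within $C't(p)^K$ of some sheet. Then near $\xi$ the current $T'$ is an integer multiple of a minimal sheet.
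\end{theorem}

Let $\ell$ belong to a small half-ball $D_r(\xi)$, and put $s=\log\ell$. The sets $\{s>\sigma\}$ are neighborhoods of $\xi$ in $\Hy^m$, and $t\le e^{-s}$. For large $s$, we have $|\nabla s|\le2$ and $\nabla s=-\nabla\log t+O(e^{-s})$, and the higher derivatives of $s$ are bounded.

Call $(v,b)$ \emph{admissible at level $\sigma$} if the graph $N$ of $v$ is a sheet in $\{s>\sigma\}$, and
\[
d\le b\ \text{ on }\supp T'\cap\{s>\sigma\},\qquad\|v\|_5+\sqrt b\le\eps_0 .
\]
Let $\beta(\sigma)$ be the infimum of such $b>0$. It is nonincreasing, and the sheet $M$ shows that $\beta(\sigma)\le Ce^{-\sigma}$. We shall prove that $\beta$ vanishes at a finite level.

\begin{lemma}[Recentering]\label{lem-rec}
Let $(v,b)$ be admissible at level $\sigma$, with $b$ small, and let $|\log b|^{-2}\le\rho\le10^{-3}$. There is a sheet $N'$ in $\{s>\sigma+100\rho\}$, with $\|v'-v\|_5\le b^{3/4}$, such that on $\supp T'\cap\{s>\sigma+100\rho\}$
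\[
\dist(p,N')\le C\osc(p)+b^{1+\gamma}.
\]
Here $\osc(p)$ is the largest diameter of a fiber of $\supp T'$ over $N$ that meets $\bB_\rho(p)$.
\end{lemma}

\begin{proof}
Cover $N\cap\{s>\sigma+50\rho\}$ by balls $B_{\rho/8}(y_j)$ centered in that set, with bounded overlap. Let $u_j$ and $h_j$ be given by Lemma \ref{lem-var} on $B_\rho(y_j)$. The averages $\bar u_j$ agree outside the exceptional sets. So $h_i-h_j$ is $O(b^{1+\gamma})$ in $L^2$ on its domain. Interior estimates for $N$ and for Jacobi fields lose only powers of $\rho$, which we absorb into $\gamma$.

Put $h=\sum\chi_jh_j$, where the $\chi_j$ are supported in $B_{\rho/4}(y_j)$ and sum to one on $N\cap\{s>\sigma+50\rho\}$. Then $\|h\|_{C^7}\le b^{7/8}$. On that set, $(\Delta^\perp-\cB)h$ is $O(b^{1+\gamma})$ in $C^5$. Hence the graph of $h$ over $N$ is the graph of a section $\tilde v$ over $\Sigma$ with $\|\tilde v-v\|_5\le b^{4/5}$, and its mean curvature is $O(b^{1+\gamma})$ in $C^4$ on $\{s>\sigma+60\rho\}$. Apply Lemma \ref{lem-solve} with $f=-\chi\cH(\tilde v)$, where $\chi$ cuts off between the levels $\sigma+60\rho$ and $\sigma+80\rho$ of this graph. This produces $N'$, within $b^{1+\gamma}$ of the graph of $h$.

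At points of $\supp T'\cap\bB_\rho(p)$ over $\cK_j$, the distance to $N'$ is at most $C(\osc(p)+|\bar u_j-h|+b^{1+\gamma})$. Elsewhere it is at most $Cb$, on a set of mass $Cb^{2+\gamma}$. The mean value inequality \eqref{mvi} for $N'$ finishes the proof.
\end{proof}

Every sheet is uniformly transverse to the fibers over $N$. Therefore
\begin{equation}\label{osc}
\osc(p)\le Cb'\quad\text{whenever $\supp T'\cap\bB_{2\rho}(p)$ lies within $b'$ of some sheet.}
\end{equation}

\begin{lemma}[Carleman estimate]\label{lem-carl}
Given $C_1$, the following holds for $\tau\ge\tau_0(C_1,m,Q)$. Let $a=\tau^{-1/3}$ and $0<b\le e^{-\tau^{3/4}}$. Let $N$ be a sheet that is minimal on $B_{16a}(y)$, where $s(y)$ is large. On that ball put $\phi=s-s(y)$ and $\varrho=\dist(y,\cdot)$. If
\begin{equation}\label{hyp}
d\le C_1b\,\exp\big(-\tau\phi+\tau\varrho^2/100\big)\circ\pi\quad\text{on $\supp T'$ over }B_{16a}(y),
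\end{equation}
then $d\le b/8$ at the points of $\supp T'$ over $y$.
\end{lemma}

\begin{proof}
Put $\psi=\phi-\varrho^2/20$ and $\varphi=\tau\psi$. On $N$ we have $\nabla^2s+ds\otimes ds=g+O(|A|)$, because $\nabla^2\ell=\ell g$ in $\Hy^m$. Also $N$ is almost vertical. Hence on $B_a(y)$
\begin{equation}\label{pc}
\nabla^2\psi+d\psi\otimes d\psi\ge\tfrac34g,\qquad\tfrac12\le|\nabla\psi|^2\le\tfrac54 .
\end{equation}
Let $u$ be given by Lemma \ref{lem-var} on $B_a(y)$, with height bound $be^{C\tau a}$. Let $\chi$ be a cutoff between $B_{a/4}$ and $B_{a/2}$, and put $d\nu=\chi e^{2\varphi}d\operatorname{vol}$. We write $\cE$ for any quantity bounded by $\tau^Cb^2e^{-c\tau^{1/3}}$.

Two kinds of terms are of this size. The errors of Lemma \ref{lem-var}, multiplied by $\tau^Ce^{C\tau a}$, are of size $\cE$ because $\tau a=\tau^{2/3}$ and $b\le e^{-\tau^{3/4}}$. The terms containing $\nabla\chi$ are bounded by $\tau^C\int e^{2\varphi}(|u|^2+|\nabla u|^2)$ over $B_{a/2}\setminus B_{a/4}$. There \eqref{hyp} gives $e^{\varphi}d\le C_1be^{-c\tau a^2}$. The weights vary by bounded factors on balls of radius $1/\tau$. So Lemmas \ref{lem-cacc} and \ref{lem-app}(2), applied to such balls, bound these terms by $\cE$.

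Set $u'=\nabla_{\nabla\varphi}u$, $\Theta=2|\nabla\varphi|^2+\Delta\varphi$ and $P=\nabla u+d\varphi\otimes u$. Put $\mathcal R=\int(|P|^2+\tau^2|u|^2)\,d\nu$. We use \eqref{inner} with $Y=\chi e^{2\varphi}\nabla\varphi$, then \eqref{outer} with $\zeta=\chi e^{2\varphi}\Theta$, and then the divergence theorem for $\chi e^{2\varphi}\Theta|u|^2\nabla\varphi$. These give
\begin{align*}
\int\big(4|u'|^2+2\nabla^2\varphi(\nabla u,\nabla u)-\Theta|\nabla u|^2\big)\,d\nu&=O(\mathcal R)+\cE,\\
\int\big(\Theta|\nabla u|^2+2\Theta\langle u,u'\rangle+\langle u,\nabla_{\nabla\Theta}u\rangle\big)\,d\nu&=O(\mathcal R)+\cE,\\
\int\big(\Theta^2|u|^2+2\Theta\langle u,u'\rangle+\langle\nabla\Theta,\nabla\varphi\rangle|u|^2\big)\,d\nu&=\cE .
\end{align*}
Add them, using $\nabla\Theta=4\nabla^2\varphi\cdot\nabla\varphi+O(\tau)$. We obtain
\[
\int\Big(|2P(\nabla\varphi)+\Delta\varphi\,u|^2+2\nabla^2\varphi(P,P)+2\nabla^2\varphi(\nabla\varphi,\nabla\varphi)|u|^2\Big)d\nu\le C\mathcal R+\cE .
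\]
By \eqref{pc}, the three terms of the integrand are bounded below, respectively, by
\[
2\tau^2|P(\nabla\psi)|^2-C\tau^2|u|^2,\qquad\tfrac32\tau|P|^2-2\tau|P(\nabla\psi)|^2,\qquad-\tau|\nabla\varphi|^2|u|^2 .
\]
Finally, \eqref{outer} with $\zeta=\chi e^{2\varphi}$ gives
\[
\int(|P|^2-|\nabla\varphi|^2|u|^2)\,d\nu=O\Big(\int|u|^2d\nu\Big)+\cE .
\]
Together these yield $\frac\tau4\int(|P|^2+|\nabla\varphi|^2|u|^2)\,d\nu\le C\mathcal R+\cE$. For large $\tau$ the term $C\mathcal R$ is absorbed, so $\int_{B_{1/\tau}(y)}|u|^2\le\cE$. By \eqref{mvi}, $d^2\le\cE\le b^2/64$ over $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-uc}]
If $\beta(\sigma)=0$ for some $\sigma$, a limit of admissible sheets contains $\supp T'\cap\{s>\sigma\}$, and the constancy theorem finishes the proof. Suppose instead that $f=-\log\beta$ is finite on $[\sigma_0,\infty)$, where $\sigma_0$ is large. We will use this observation: in Lemma \ref{lem-rec}, if the new error $b'$ is at most $b/4$, then $(v',b')$ is admissible.

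\emph{Step 1: a first lower bound for $f$.} Apply Lemma \ref{lem-rec} with $\rho=10^{-3}$ and $b\le2\beta(\sigma)$. By \eqref{osc} and the hypothesis, the new error is at most $C'e^{-K\sigma}+b^{1+\gamma}$. Either this is at most $b/4$, or $b\le C'e^{-K\sigma}$. In both cases
\[
\beta(\sigma+1)\le C'e^{-K\sigma}+(2\beta(\sigma))^{1+\gamma}.
\]
Since $\beta\to0$, it follows that $f(\sigma)\ge K\sigma-C'$.

\emph{Step 2: choice of a level.} Put $c_1=10^{-3}$ and
\[
G(\Lambda)=\inf_{\sigma\ge\sigma_0}\big[f(\sigma)-(K-1)\sigma+\Lambda e^{-c_1\sigma}\big].
\]
As $\Lambda\to\infty$ we have $G\to\infty$ by Step 1, and $G/\Lambda\to0$ because $f$ is finite. Let $\sigma=\sigma(\Lambda)$ attain the infimum up to $1$. Put $X=\Lambda e^{-c_1\sigma}$ and $\tau=K-1+c_1X$. Since $X\le G+C'$, we have $\sigma\to\infty$.

We claim that $f(\sigma)\ge\tau^{3/4}$ for arbitrarily large $\Lambda$. Otherwise $G\le X+(K+X)^{3/4}$ for all large $\Lambda$, and hence
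\[
G(\Lambda/2)\le G(\Lambda)+1-\tfrac12X\le\tfrac12G(\Lambda)\big(1+CG(\Lambda)^{-1/4}\big).
\]
Then $G(2^j)$ grows geometrically, so the product of the last factors converges. This gives $G(2^j)\ge c'2^j$, contradicting $G/\Lambda\to0$.

Fix such a large $\Lambda$ and put $b=\beta(\sigma)\le e^{-\tau^{3/4}}$. Since $\sigma$ almost attains the infimum,
\begin{equation}\label{touch}
\beta(\sigma+h)\le3b\,e^{-\tau h+c_1\tau h^2}\qquad(|h|\le1).
\end{equation}

\emph{Step 3: improvement at that level.} We have $\tau\ge K-1$, so $\tau$ is large when $K$ is. Put $a=\tau^{-1/3}$. Take an admissible pair at level $\sigma-35a$ with error $b_-\in[b,be^{C\tau a}]$, and recenter it with $\rho=1/\tau$. Note that $b_-^{1+\gamma}\le be^{-c\tau^{3/4}}$. Let $p\in\supp T'$ and $h=s(p)-\sigma$. By \eqref{osc}, the new sheet $N'$ satisfies
\[
\dist(p,N')\le C\beta(\sigma+h-5\rho)+be^{-c\tau^{3/4}}\qquad(h>-34a).
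\]
If $h\ge a$, then \eqref{touch} and the monotonicity of $\beta$ make this at most $b/8$.

Now let $0<h<a$, and let $y$ be the projection of $p$ to $N'$. Over $B_{16a}(y)$ we have $s-\sigma=h+\phi+O(1/\tau)$ with $|\phi|\le2\varrho$, and
\[
-(h+\phi)+c_1(h+\phi)^2\le-\phi+2c_1\phi^2\le-\phi+\varrho^2/100 .
\]
So \eqref{touch} gives \eqref{hyp}, with $C_1=C_1(m,Q)$. If $K>\tau_0+1$, Lemma \ref{lem-carl} yields $\dist(p,N')\le b/8$ here too. Thus $(v',b/8)$ is admissible at level $\sigma$. This contradicts $\beta(\sigma)=b>0$.
\end{proof}

\section{Regularity Theorem for Higher Multiplicity}\label{sec-reg}

The idea is to find a half-ball in which $T$ splits into as many clusters as possible. Each cluster must then collapse rapidly, and Theorem \ref{thm-uc} makes it smooth. Since $\Gamma$ is rough, we must first show that clusters which have separated stay apart.

All half-balls in this section are centered on $\Gamma$. Two sheets in $D_r(\xi)$ are \emph{$\kappa$-separated with size $\sigma>0$} if
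\[
\big||v-v'|-\sigma(t/r)^n\big|\le\kappa\sigma\quad\text{on }\Sigma\cap D_r(\xi).
\]
We argue repeatedly with sequences in which $\delta$ and the norms of the sheets tend to zero. We dilate $D_r(\xi)$ to $D_1$ and rotate, so that $\Sigma$ and the sheets converge locally to $\Hy^n$. Subsequences are taken without comment.

\begin{lemma}\label{lem-sep}
There are small constants $\kappa\le10^{-n}$, $\theta\le\frac18$ and $\eta_0$ with the following property. Suppose that $\delta$ and the norms of two sheets are at most $\eta_0$, and that the sheets are $\kappa$-separated in $D_r(\xi)$ with size $\sigma$. If $\xi'\in\Gamma$ and $|\xi'-\xi|\le r/2$, then they are $\kappa/2$-separated in $D_{\theta r}(\xi')$, with size between $\frac12\theta^n\sigma$ and $2\theta^n\sigma$. Moreover $|v-v'|\ge\frac14\sigma(t/r)^n$ on $\Sigma\cap D_{3r/4}(\xi)\cap\{t\ge\theta r/30\}$.
\end{lemma}

\begin{proof}
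Along a sequence with $\eta_0\to0$, the quotients $(v-v')/\sigma$ converge locally to a bounded Jacobi field $t^nH$. By Lemma \ref{lem-decay}, they are uniformly small in $D_{0.8}$ where $t$ is small. So the convergence is uniform in $D_{0.8}$. Lemma \ref{lem-lin} gives $|DH|\le C$ in $D_{0.9}$, while $||H|-1|\le\kappa t^{-n}$. For a small fixed $\kappa$, it follows that
\begin{equation}\label{Hlow}
\tfrac12\le|H|\le\tfrac32\quad\text{in }D_{3/4}.
\end{equation}
Choose $\theta$ so that $H$ oscillates by at most $\kappa/16$ on half-balls of radius $\theta$ there. The conclusions then hold far along the sequence, with size $\theta^n|H(\xi',0)|\sigma$.
\end{proof}

\begin{definition}
A \emph{$k$-configuration of quality $\eta$} in $D_r(\xi)$, where $r\le\eta$, consists of pairwise $\kappa$-separated sheets $N_1,\dots,N_k$ in $D_r(\xi)$ and an \emph{error} $b>0$, subject to the following conditions. Here $\sigma$ is the least size of a pair, and $\sigma=1$ if $k=1$.
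\begin{enumerate}
\item $\supp T\cap D_r(\xi)$ lies within $b$ of $\bigcup N_i$.
\item For each $i$, some point of $\supp T\cap\{|p-(\xi,r/2)|<r/4\}$ lies within $b$ of $N_i$.
\item $b\le\eta\sigma$, and $\|v_i\|_5+\sqrt b\le\eta$ for each $i$.
\end{enumerate}
\end{definition}

For small $\eta$, the sheets are much farther apart than $b$ where $t\ge r/5$. By (2), each then carries a piece of positive degree. Hence $k\le Q$.

\begin{lemma}\label{lem-deep}
Consider a sequence of configurations with $\eta,\delta\to0$, and points $p\in\supp T\cap D_{r/3}(\xi)$ with $t(p)/r\to0$. Then $\dist(p,\bigcup N_i)/b\to0$.
\end{lemma}

\begin{proof}
Let $\xi'\in\Gamma$ be nearest to $x(p)$, and choose $l$ with $\theta^lr$ comparable to $t(p)$. Dilate $D_{\theta^lr}(\xi')$ to $D_1$. Iterating Lemma \ref{lem-sep} at $\xi'$ gives sizes $\sigma_j$ for each pair of sheets, with $\sigma_{l-j}\le(2\theta^{-n})^j\sigma_l$. So the difference of the pair, divided by $\sigma_l$, converges to a nonzero Jacobi field $t^nH$ on $\Hy^n$ that is bounded by $CR^{n+1/3}$ on $D_R$ for $R\geq1$. By Lemma \ref{lem-lin}(1), $H$ is constant.

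Let $N_1$ be the sheet nearest to $p$. For each $j$, either $(v_j-v_1)/b\to a_jt^n$ for a constant vector $a_j$, or $|v_j-v_1|/b\to\infty$ locally uniformly. The part of $T$ within $b$ of the sheets of the first kind is thus a piece over each compact set. By Lemma \ref{lem-blow}, it blows up to a minimizer $w$ on $\Hy^n$, all of whose values are within $1$ of $\{a_jt^n\}$. So $|w|\le C(1+t^n)$. Lemma \ref{lem-lin}(1) on $D_R$, with $R\to\infty$, shows that $t^{-n}w$ is constant. Letting $t\to\infty$, we see that its values are among the $a_j$. The Hausdorff convergence now gives the lemma.
\end{proof}

\begin{lemma}[Splitting or decay]\label{lem-alt}
Given $\eta'>0$ and $K\ge n+1$, there is $\eta\in(0,\eta')$ with the following property. If $\delta\le\eta$ and $T$ has a $k$-configuration of quality $\eta$ in $D_r(\xi)$, then one of the following holds.
\begin{enumerate}
\item[(a)] For some $k'>k$, there is a $k'$-configuration of quality $\eta'$ in a half-ball contained in $D_r(\xi)$.
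\item[(b)] For every $\xi'\in\Gamma$ with $|\xi'-\xi|\le r/16$, there is a $k$-configuration of quality $\eta$ in $D_{\theta r}(\xi')$, with error $\theta^Kb$ and least size at least $\theta^{n+1}\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that both fail along a sequence with $\eta\to0$. By \eqref{Hlow} and $\sigma/b\to\infty$, the parts of $T$ near the different $N_i$ are pieces over each compact subset of $D_{3/4}$. By Lemma \ref{lem-blow}, they blow up to bounded minimizers $w_i=t^nW_i$ on $\Hy^n\cap D_{3/4}$.

We first realize Jacobi fields by sheets. Let $h$ be a bounded Jacobi field on $\Hy^n\cap D_{3/4}$, so that $h=O(t^n)$ on smaller half-balls. Cut it off outside $D_{0.7}$ and below height $\eps$, and transplant it to $\Sigma$, obtaining $h_\eps$. In $D_{0.7}$, the $C^{3,1/2}$ norm of $\cH(v_i+bh_\eps)$ is at most $b(C\eps^n+o(1))$. Remove this error in $D_{0.65}$ by Lemma \ref{lem-solve}, and let $\eps\to0$ slowly. We get sheets $v_i[h]$ in $D_{0.6}$ with
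\[
\|v_i[h]-v_i\|_5\le C(h)\,b,\qquad(v_i[h]-v_i)/b\to h\quad\text{uniformly in }D_{0.6}.
\]

\emph{Case 1: the values of $W_i(x,0)$ coincide, for every $i$ and every $|x|<\frac14$.} By Lemma \ref{lem-lin}(2), $w_i$ is single-valued in $D_{1/4}$. Use the sheets $v_i[\bar w_i]$. In $D_{1/5}$, the support of $T$ lies within $o(b)$ of their union. This follows from Lemma \ref{lem-blow} where $t$ is bounded below, and from Lemma \ref{lem-deep} where $t\to0$. Lemma \ref{lem-blow} also gives condition (2) in $D_\theta(\xi')$.

The old sheets are $\kappa/2$-separated in $D_\theta(\xi')$, with sizes at least $\frac12\theta^n\sigma$. They have been moved by $O(b)=o(\sigma)$, so the new sheets are $\kappa$-separated with the same sizes. Finally,
\[
\|v_i[\bar w_i]\|_5+\sqrt{\theta^Kb}\le\|v_i\|_5+Cb+\tfrac12\sqrt b\le\eta .
\]
So (b) holds, a contradiction.

\emph{Case 2: some $W_i(x_0,0)$, with $|x_0|<\frac14$, has two distinct values.} For each $i$, let $a_{ij}$ be the distinct values of $W_i(x_0,0)$. Use the sheets $v_i[a_{ij}t^n]$; there are $k'>k$ of them. Take $\xi'\in\Gamma$ converging to $x_0$, and let $\rho=\theta^l$ be small and fixed. By Lemmas \ref{lem-lin}(1), \ref{lem-blow} and \ref{lem-deep}, conditions (1) and (2) hold in $D_\rho(\xi')$ with error $\rho^{n+\alpha/2}b$.

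Two new sheets with the same $i$ are $\kappa$-separated there, with size $\rho^nb|a_{ij}-a_{ij'}|$. Two with different $i$ are $\kappa$-separated by $l$ applications of Lemma \ref{lem-sep}, with size at least $(\theta^n/2)^l\sigma\gg b$. So the ratio of the error to the least size is less than $\eta'$ if $l$ is large. The norms tend to zero. Hence (a) holds, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-C}]
The regular set is open by its definition. Take $K\ge n+3$ at least as large as in Theorem \ref{thm-uc}. Choose $\eta_{Q+1}\le\eta_0$ so small that configurations of this quality have $k\le Q$. For $k=Q,\dots,1$, let $\eta_k$ be given by Lemma \ref{lem-alt} for $\eta'=\eta_{k+1}$. Finally choose $\delta\le\eta_1$ so that $\|v_0\|_5\le\eta_1/2$.

Let $D$ be any half-ball near $0$. By Theorem \ref{thm-A}, $M$ is a $1$-configuration of quality $\eta_1$ in all sufficiently small half-balls inside $D$. Let $k$ be the largest integer for which some $D_r(\xi)\subset D$ carries a $k$-configuration of quality $\eta_k$. We show that $\xi$ is regular.

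By maximality, alternative (a) never occurs for a $k$-configuration of quality $\eta_k$ inside $D$. So we may iterate (b). For every $\xi'\in\Gamma$ with $|\xi'-\xi|\le r/16$ and every $l\ge1$, we get a $k$-configuration in $D_{\theta^lr}(\xi')$ with error $\theta^{Kl}b$ and least size at least $\theta^{(n+1)l}\sigma$.

Let $y=(x,t)\in\Sigma$ be close to $\xi$. Take $\xi'\in\Gamma$ nearest to $x$, and choose $l$ with $\theta/8<t/(\theta^lr)\le1/8$. The last assertion of Lemma \ref{lem-sep} applies on a connected region containing $\bB_1(y)$ and the ball in condition (2). Hence $T$ consists, in $\bB_1(y)$, of $k$ pieces of positive degree. Each lies within $C't^K$ of a sheet, and their mutual distances are at least $c't^{n+1}$.

Consequently, for small $t$, the relation ``distance less than $t^{n+2}$'' divides the fiber of $\supp T$ over $y$ into exactly $k$ classes. These do not depend on the choices made, and they form a $k$-fold covering of $\Sigma$ near $\xi$. By (F), the covering is trivial over a smaller half-ball. There $T=T_1+\dots+T_k$, where the $T_i$ are pieces with disjoint supports. Each satisfies the hypothesis of Theorem \ref{thm-uc}, and so is an integer multiple of a minimal sheet near $\xi$. Thus $\xi$ is regular. Since $D$ was arbitrary, the regular points are dense.
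\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{An} M. Anderson, \emph{Complete minimal varieties in hyperbolic space}, Invent. Math. 69 (1982), 477--494.

\bibitem{BD} C. Brena, S. Decio, \emph{Unique continuation for area minimizing currents}, arXiv:2406.07600.

\bibitem{BDF} C. Brena, C. De Lellis, F. Franceschini, \emph{$C^\infty$ rectifiability of stationary integral varifolds}, preprint, 2025.

\bibitem{CM} T. H. Colding, W. P. Minicozzi II, \emph{Minimal submanifolds confined in space}, arXiv:2605.15031.

\bibitem{DDHM} C. De Lellis, G. De Philippis, J. Hirsch, A. Massaccesi, \emph{On the boundary behavior of mass-minimizing integral currents}, Mem. Amer. Math. Soc. 291 (2023).

\bibitem{DS1} C. De Lellis, E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011), no. 991.

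\bibitem{DS2} C. De Lellis, E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. 24 (2014), 1831--1884.

\bibitem{FMN} C. Fefferman, S. Mitter, H. Narayanan, \emph{Testing the manifold hypothesis}, J. Amer. Math. Soc. 29 (2016), 983--1049.

\bibitem{FR} I. Fleschler, R. Resende, \emph{On the regularity of area minimizing currents at boundaries with arbitrary multiplicity}, arXiv:2410.04566.

\bibitem{HS} A. Halavati, L. Spolaor, \emph{Carleman estimates for stationary $Q$-valued maps: a variational approach}, arXiv:2508.14388.

\bibitem{HL} R. Hardt, F.-H. Lin, \emph{Regularity at infinity for area-minimizing hypersurfaces in hyperbolic space}, Invent. Math. 88 (1987), 217--224.

\bibitem{HvL} R. Harvey, H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982), 47--157.

\bibitem{JX1} X. Jiang, J. Xie, \emph{Asymptotics of high-codimensional area-minimizing currents in hyperbolic space}, arXiv:2601.04027.

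\bibitem{JX2} X. Jiang, J. Xie, \emph{Mass bounds for confined area-minimizing minimal surfaces}, arXiv:2609.01324.

\bibitem{Lin} F.-H. Lin, \emph{Asymptotic behavior of area-minimizing currents in hyperbolic space}, Comm. Pure Appl. Math. 42 (1989), 229--242.

\bibitem{LS} J. D. Lotay, F. Schulze, \emph{Consequences of strong stability of minimal submanifolds}, arXiv:1802.03941.

\bibitem{Ma} R. Mazzeo, \emph{Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds}, Amer. J. Math. 113 (1991), 25--45.

\bibitem{Se} A. Seppi, \emph{Minimal discs in hyperbolic space bounded by a quasicircle at infinity}, arXiv:1411.3412.

\bibitem{Si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, Canberra, 1983.

\bibitem{TW} C.-J. Tsai, M.-T. Wang, \emph{A strong stability condition on minimal submanifolds and its implications}, arXiv:1710.00433.

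\end{thebibliography}
\end{document}
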